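\documentclass[12pt,oneside]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{assHyp}{Assumption (Hyp)}
\newtheorem*{assCplx}{Assumption (Cplx)}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\Hb}{\overline{H}}
\newcommand{\Rad}{\mathrm{Rad}}
\newcommand{\Ex}{\mathrm{Ex}}

\title[$\ell^p$-cohomology of hyperbolic groups]{$\ell^p$-cohomology of hyperbolic groups:\\ non-vanishing in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the reduced $\ell^p$-cohomology of a hyperbolic group skips no degree. If some uniformly bounded Banach representation has non-zero cohomology in degree $N$, then in each degree $1\le k<N$ the reduced $\ell^p$-cohomology is non-zero for all $1/p$ in an interval of length $1/Q$, where $Q$ is the conformal dimension of the boundary. This length is optimal. We also show that every $n$-dimensional Hadamard manifold of pinched negative curvature has non-zero $L^p$-cohomology in each degree $1\le k<n$ for some $p$, whatever the pinching. The proofs rest on a self-improvement property of radial homotopy operators.
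\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a hyperbolic group, and give its boundary $Z$ a visual metric of Hausdorff dimension $D$. The boundary representations of $\Gamma$ act on the fractional Sobolev spaces $W^{s,p}(Z)$. Boucher and \v{S}pakula showed that they are uniformly bounded for $0<s<1$, $sp<D$ \cite{BS1}, and found their growth in the limit $s=0$ \cite{BS2}. At the opposite limit $sp=D$ one obtains cohomology: by Bourdon and Pajot \cite{BP}, the space $W^{D/p,p}(Z)$ modulo constants is $H^1(\Gamma,\ell^p\Gamma)$.

Much of the interest in boundary representations comes from this endpoint. It shows that every non-elementary hyperbolic group has non-zero first cohomology in a uniformly convex space, even when the group has property (T). The proper actions on $L^p$-spaces of Yu and Nica \cite{Yu,Nica} strengthen this fact. Shalom's conjecture asks for an analogue with uniformly bounded representations on Hilbert spaces; see \cite{Nis,DM,GZ}.

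\medskip

All of this concerns degree one. For the real hyperbolic space $\mathbb{H}^n$ it is the first step of a longer pattern. The boundary representation on differential forms produces reduced $L^p$-cohomology in each degree $1\le k\le n-1$, exactly when
\begin{equation}\label{eq:real}
\frac{k-1}{n-1}<\frac1p<\frac{k}{n-1},
\end{equation}
see \cite[\S8]{Gro} and \cite{P2}. The boundary of a general hyperbolic group carries no differential forms. We show that the pattern persists nevertheless.

\begin{assHyp}
$\Gamma$ is a non-elementary hyperbolic group. We write $Q$ for the conformal dimension of $\partial\Gamma$, that is, the infimum of the dimensions of the Ahlfors regular metrics quasisymmetric to a visual metric. We write $N$ for the largest degree in which $H^N(\Gamma,\mathcal V)\ne0$ for some uniformly bounded representation on a Banach space $\mathcal V$.
\end{assHyp}

The number $N$ is at most the real cohomological dimension of $\Gamma$. If $\Gamma$ is the fundamental group of a closed aspherical $n$-manifold, then $N=n$, as the orientation character shows. Reduced cohomology, the quotient of the cocycles by the closure of the coboundaries, is denoted by $\Hb$.

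\begin{theorem}\label{thm:main}
Suppose (Hyp). Then $\Hb^k(\Gamma,\ell^p\Gamma)\neq0$ for some $p\in[1,\infty)$ if and only if $1\le k\le N$. More precisely, $\Hb^N(\Gamma,\ell^1\Gamma)\ne0$, and there are numbers
\[
0=a_0<a_1<\dots<a_{N-1}\le1,\qquad a_k-a_{k-1}\ge 1/Q,
\]
such that for each $1\le k\le N-1$:
\begin{enumerate}
\item $\Hb^k(\Gamma,\ell^p\Gamma)\ne0$ whenever $a_k-1/Q<1/p<a_k$;
\item $H^j(\Gamma,\ell^p\Gamma)=0$ whenever $j>k$ and $0<1/p<a_k$.
\end{enumerate}
\end{theorem}

For a cocompact lattice in $SO(n,1)$ we have $N=n$ and $Q=n-1$. This forces $a_k=k/(n-1)$, and (1) becomes \eqref{eq:real}. So the length $1/Q$ cannot be increased. In general, the quasi-isometry invariants $p_k=\sup\{p\mid\Hb^k(\Gamma,\ell^p\Gamma)\neq0\}$, $1\le k\le N$, are strictly decreasing: (1) and (2) give $1/p_{k+1}\ge1/p_k+1/Q$.

The closest earlier work is by Bourdon \cite{Bou}, who proved vanishing in degrees $j\ge2$ in terms of the conformal dimension. Since $a_k\ge k/Q$, part (2) contains the bound $p>Q/(j-1)$ of that kind. Non-vanishing was known in degree one \cite{Gro,BP}, and in higher degrees for special classes, such as homogeneous spaces \cite{P2} and buildings in top degree \cite{LN}. We know of no earlier non-vanishing theorem in the intermediate degrees for general hyperbolic groups, or even for general closed negatively curved manifolds.

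When $Q$ is small, the intervals in Theorem \ref{thm:main} can be located well enough to catch $p=2$.

\begin{corollary}\label{cor:betti}
Suppose (Hyp), with $N=2k$ and $Q<2k$. Then the $\ell^2$-Betti number $b_k^{(2)}(\Gamma)$ is positive. In particular, a closed aspherical $2k$-manifold $M$ with hyperbolic fundamental group and $Q<2k$ satisfies $(-1)^k\chi(M)>0$.
\end{corollary}

The group action is only needed to reach \emph{reduced} cohomology. Without it we obtain the following.

\begin{theorem}\label{thm:manifold}
Let $M$ be a complete simply connected Riemannian manifold of dimension $n\ge2$, with sectional curvature in $[-b^2,-1]$. For each $1\le k\le n-1$, the de Rham cohomology $L^pH^k(M)$ is non-zero for all $1/p$ in an open subinterval of $(0,1)$ of length $\frac1{(n-1)b}$.
\end{theorem}

Pulling back forms from the sphere at infinity \cite{Gro,GT} gives non-vanishing for $1-\frac{n-k}{(n-1)b}<\frac1p<\frac{k}{(n-1)b}$. That range is empty as soon as $b\ge\frac n{n-1}$. Theorem \ref{thm:manifold} has no such restriction.

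\medskip

Our proof does not exhibit a cocycle. We let $a_k$ be the critical value of $1/p$ below which cocycles of degree greater than $k$ can be pushed radially to infinity with exponential decay in $\ell^p$. We then show that if cohomology in degree $k$ vanishes at such a $p$, the pushing can be improved, and $1/p$ increases by almost $1/Q$. This is impossible close to $a_k$. The gain comes from commutators with cut-off functions whose gradients lie in $\ell^q$ for all $q>Q$.

These cut-offs are the degree one classes of \cite{BP}. Radial homotopies are the usual tool for vanishing theorems \cite{Gro,P2,Bou}, and products in $L^p$-cohomology were used by Pansu \cite{P3}. The new ingredient is the improvement step, Propositions \ref{prop:basic} and \ref{prop:improve}.

\section{Preliminaries}

\subsection{Setup}
Most of the argument takes place in the following setting.

\begin{assCplx}
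$X$ is a connected, unbounded, uniformly contractible simplicial complex with bounded vertex degrees. Its vertex set $X^0$ has a metric $\rho$, quasi-isometric to the path metric via the identity, and there are $\delta,\kappa\ge0$ with two properties. First, the Gromov products $\langle x,y\rangle_o=\frac12(\rho(o,x)+\rho(o,y)-\rho(x,y))$ satisfy
\[
\langle x,y\rangle_o\ge\min(\langle x,w\rangle_o,\langle w,y\rangle_o)-\delta .
\]
Second, any $x,y\in X^0$ are joined by a \emph{rough geodesic}, a map $\gamma:[0,\rho(x,y)]\to X^0$ with $\big|\rho(\gamma(s),\gamma(s'))-|s-s'|\big|\le\kappa$ for all $s,s'$.
\end{assCplx}

We call $X$ \emph{cocompact} if its $\rho$-preserving automorphisms have finitely many orbits of vertices.

Orient the simplices of $X$. Let $C^j$ be the space of all real $j$-cochains, and let $d$ be the coboundary. We write $H^j_p(X)$ and $\Hb^j_p(X)$ for the cohomology and the reduced cohomology of the complex of $\ell^p$ cochains.

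Under (Hyp), we take for $X$ a contractible Rips complex of $\Gamma$ \cite[III.$\Gamma$.3]{BH}, with the word metric. It satisfies (Cplx) and is cocompact. Its real chain complex is a finite resolution of $\R$ by finitely generated projective $\R\Gamma$-modules. Hence $H^j_p(X)=H^j(\Gamma,\ell^p\Gamma)$, and likewise for $\Hb$.

\subsection{Notation}
Choose a vertex $\dot\sigma$ of each simplex $\sigma$. In distances and set memberships, $\sigma$ stands for $\dot\sigma$. A function $\phi$ on $X^0$ acts on cochains by $(\phi\omega)(\sigma)=\phi(\dot\sigma)\omega(\sigma)$. The cochain equal to $1$ on $\sigma$ and to $0$ elsewhere is $\one_\sigma$. For $1\le p\le\infty$, $\eps\in\R$ and $x\in X^0$, put
\[
\|\omega\|_{p,\eps,x}=\big\|e^{\eps\rho(x,\cdot)}\omega\big\|_{\ell^p}.
\]
This norm is non-increasing in $p$. The symbol $\prec$ denotes an inequality up to a multiplicative constant. Such constants never depend on vertices, simplices or cochains.

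\subsection{Cones}
For $A\ge0$ and $o,x\in X^0$, the cone behind $x$ as seen from $o$ is
\[
U_A(o,x)=\{y\mid\langle o,y\rangle_x\le A\}=\{y\mid\rho(o,y)\ge\rho(o,x)+\rho(x,y)-2A\}.
\]
Equivalently, $y\in U_A(o,x)$ when $\langle x,y\rangle_o\ge\rho(o,x)-A$. Moving $x$ or $y$ by a bounded distance changes the aperture $A$ by a bounded amount.

\begin{lemma}\label{lem:cones}
Suppose (Cplx).
\begin{enumerate}
\item[(a)] If $y\in U_A(o,x)$ and $w\in U_B(o,y)$, then $w\in U_{A+B}(o,x)$.
\item[(b)] If $y\in U_A(o,x)\cap U_B(x,w)$, then $w\in U_{A+B}(o,x)$.
\item[(c)] If $U_A(o,x)$ meets $U_A(o,x')$, then $\rho(x,x')\le|\rho(o,x)-\rho(o,x')|+2A+2\delta$.
\item[(d)] If $x_{i+1}\in U_A(o,x_i)$ and $\rho(o,x_{i+1})\ge\rho(o,x_i)+\delta$ for $0\le i<n$, then $x_n\in U_{A+\delta}(o,x_0)$.
\item[(e)] If $U_A(x,y)$ meets $U_B(o,x)$ and $\rho(x,y)>A+B+2\delta$, then $U_A(x,y)\subseteq U_{B+\delta}(o,x)$.
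\end{enumerate}
\end{lemma}

\begin{proof}
For (a), combine the two defining inequalities with $\rho(x,y)+\rho(y,w)\ge\rho(x,w)$. For (b), combine them with $\rho(o,w)\ge\rho(o,y)-\rho(w,y)$. In (c), hyperbolicity gives $\langle x,x'\rangle_o\ge\min(\rho(o,x),\rho(o,x'))-A-\delta$, which is the claim.

For (d), we show $\langle x_i,x_n\rangle_o\ge\rho(o,x_i)-A-\delta$ by descending induction on $i$. The case $i=n$ is clear, and the step is
\[
\langle x_i,x_n\rangle_o\ge\min\big(\rho(o,x_i)-A,\ \rho(o,x_{i+1})-A-\delta\big)-\delta=\rho(o,x_i)-A-\delta.
\]

For (e), let $w_0$ lie in both cones and let $w\in U_A(x,y)$. Then $\langle w,w_0\rangle_x\ge\rho(x,y)-A-\delta>B+\delta$. Since $\min(\langle o,w\rangle_x,\langle w,w_0\rangle_x)\le\langle o,w_0\rangle_x+\delta\le B+\delta$, we get $\langle o,w\rangle_x\le B+\delta$.
\end{proof}

Fix $o$, $y$ and $m\ge0$. By (c) and bounded geometry, the number of simplices $\sigma$ with $y\in U_A(o,\sigma)$ and $\rho(o,\sigma)\in[m,m+1)$ is bounded in terms of $A$. The same holds with $\rho(\sigma,y)\in[m,m+1)$ instead, because $0\le\rho(o,\sigma)+\rho(\sigma,y)-\rho(o,y)\le2A$. We refer to these two facts as \emph{bounded overlap}.

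\subsection{Radial contractions}
A matrix $T=(T(\tau,\sigma))$ indexed by simplices is \emph{$A$-radial from $o$} if $T(\tau,\sigma)\neq0$ implies $\tau\in U_A(o,\sigma)$. Its rows are finitely supported, so it acts on all cochains, and products of such matrices are associative. By Lemma \ref{lem:cones}(a), apertures add under products. The coboundary $d$ is radial from every vertex, with a fixed aperture.

\begin{lemma}\label{lem:operators}
Let $T$ be $A$-radial from $o$, let $\eps>0$, and let $x\in X^0$.
\begin{enumerate}
\item[(a)] If $p<\infty$ and $\|T\one_\sigma\|_{p,\eps,\sigma}\le L$ for all $\sigma$, then $\|T\omega\|_{p,\eps',x}\prec L\|\omega\|_{p,\eps',x}$ for $0\le\eps'<\eps$.
\item[(b)] If the entries of $T$ are bounded by $L$, then $\|T\omega\|_\infty\prec L\|\omega\|_{\infty,\eps,x}$ and $|T\omega(\tau)|\prec L(1+\rho(o,\tau))\|\omega\|_\infty$.
\end{enumerate}
The implied constants depend only on $X$, $A$, $\eps$ and $\eps'$.
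\end{lemma}

\begin{proof}
(a) Let $T_m$ consist of the entries with $\rho(\sigma,\tau)\in[m,m+1)$. By bounded overlap, each row of $T_m$ has at most $n_A$ non-zero entries, for some constant $n_A$. Thus
\[
|T_m\omega(\tau)|^p\le n_A^{p-1}\sum_\sigma|T_m(\tau,\sigma)|^p|\omega(\sigma)|^p .
\]
The weights at $\sigma$ and $\tau$ differ by a factor at most $e^{\eps'(m+1)}$. Summing over $\tau$ gives $\|T_m\omega\|_{p,\eps',x}\le n_ALe^{-\eps m+\eps'(m+1)}\|\omega\|_{p,\eps',x}$. Now sum over $m$.

(b) Row $\tau$ has boundedly many non-zero entries with $\rho(o,\sigma)\in[m,m+1)$, and none once $m>\rho(o,\tau)+2A$. This gives the second bound. The first follows because $\rho(x,\sigma)\ge|\rho(o,\sigma)-\rho(o,x)|$.
\end{proof}

For $k\ge0$ and $1\le p\le\infty$, we consider the following property of $X$.

\medskip\noindent
$(\Rad_{k,p})$ \emph{There are $A,L,\eps>0$ such that for every $o\in X^0$ there are operators $h^o:C^j\to C^{j-1}$, $j>k$, which are $A$-radial from $o$ and satisfy $dh^o+h^od=1$ on $C^j$ for all $j>k$. Moreover, for all $\sigma$, we have $\|h^o\one_\sigma\|_{p,\eps,\sigma}\le L$ if $p<\infty$, and $\|h^o\one_\sigma\|_\infty\le L$ if $p=\infty$.}
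\medskip

The property becomes weaker as $k$ or $p$ increases. By Lemma \ref{lem:operators}(a) with $\eps'=0$,
\begin{equation}\label{eq:vanish}
(\Rad_{k,p}),\ p<\infty\quad\Longrightarrow\quad H^j_p(X)=0\ \text{ for all }j>k.
\end{equation}

\begin{lemma}\label{lem:naive}
Under (Cplx), property $(\Rad_{0,\infty})$ holds.
\end{lemma}

\begin{proof}
Choose a rough geodesic $\gamma_v$ from $o$ to each vertex $v$. For integers $m\ge0$, put $f_m(v)=\gamma_v(\min(m,\rho(o,v)))$. By Lemma \ref{lem:cones}(c), for each simplex $\sigma$ the points $f_m(v)$ and $f_{m+1}(v)$, $v\in\sigma$, lie at bounded distance from $f_m(\dot\sigma)$.

A reduced cycle supported in a ball of radius $R$ bounds a chain in a concentric ball whose radius depends only on $R$. The $\ell^1$-norm of that chain can be taken to be at most $C(R)$ times that of the cycle, since such pairs of balls have finitely many isomorphism types. By induction on dimension, we can therefore extend the $f_m$ to chain maps and find $c_m$ with
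\[
\partial c_m+c_m\partial=f_{m+1}-f_m ,
\]
such that $f_m(\sigma)$ and $c_m(\sigma)$ have bounded norm and are supported at bounded distance from $f_m(\dot\sigma)$. We take $f_0=0$ in positive dimensions. We also take $f_m(\sigma)=\sigma$ and $c_m(\sigma)=0$ when all vertices of $\sigma$ are within distance $m$ of $o$.

Then $c=\sum_mc_m$ satisfies $\partial c+c\partial=1$ in positive dimensions. For a suitable constant $A$, a simplex $\tau$ occurs in $c_m(\sigma)$ only if $\sigma\in U_A(o,\tau)$ and $|\rho(o,\tau)-m|\le A$. So the transpose $h^o$ of $c$ is radial, with bounded entries.
\end{proof}

Vanishing of cohomology will be used through the following uniform statement, where $k\ge1$ and $p<\infty$.

\medskip\noindent
$(\Ex_{k,p})$ \emph{For all $\eps,\alpha>0$ there is $K$ with the following property. If $\omega\in C^k$ is a cocycle and $\|\omega\|_{p,\eps,x}\le1$ for some $x$, then there is $\eta\in C^{k-1}$ with $\|\eta\|_p\le K$ and $\|\omega-d\eta\|_p\le\alpha$.}

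\begin{lemma}\label{lem:ex}
Property $(\Ex_{k,p})$ holds if $H^k_p(X)=0$. It also holds if $X$ is cocompact and $\Hb^k_p(X)=0$.
\end{lemma}

\begin{proof}
The first claim is the open mapping theorem. For the second, an automorphism changes the chosen vertices $\dot\sigma$ by a bounded distance, so we may assume that $x$ lies in a fixed finite set. The cocycles in question then form a compact subset of $\ell^p$. Take a finite $\alpha/2$-net in it, and approximate each point of the net within $\alpha/2$ by a coboundary.
\end{proof}

\subsection{Cut-offs}\label{sub:cutoffs}
Let $1\le q<\infty$. We say that $X$ \emph{has $q$-cut-offs} if there are $A,C,\eps_0>0$ such that for all $o,x\in X^0$ there is $\psi:X^0\to[0,1]$ with
\[
\psi=1\text{ on }U_\kappa(o,x),\qquad\psi=0\text{ outside }U_A(o,x),\qquad\|d\psi\|_{q,\eps_0,x}\le C.
\]

\begin{lemma}\label{lem:partition}
Suppose (Cplx), and that $X$ has $q$-cut-offs. There is $A_0$ with the following property. Let $x\in X^0$ and $t\ge0$, and put
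\[
Y=\{y\in X^0\mid|\rho(x,y)-t|\le\kappa\},\qquad U_y=U_{A_0}(x,y).
\]
Then there are functions $\phi_y:X^0\to[0,1]$, $y\in Y$, such that:
\begin{enumerate}
\item[(a)] $\sum_y\phi_y\le1$, with equality at every $w$ with $\rho(x,w)\ge t$;
\item[(b)] every simplex meeting the support of $\phi_y$ has all its vertices in $U_y$;
\item[(c)] the commutator $D_y\omega=d(\phi_y\omega)-\phi_y\,d\omega$ is supported in $U_y$, and for $1/r=1/p+1/q\le1$ and $0\le\eps\le\eps_0$ it satisfies, uniformly in $t$,
\[
\|D_y\omega\|_{r,\eps,y}\prec\|\one_{U_y}\omega\|_{p,\eps-\eps_0,y}\le\|\one_{U_y}\omega\|_p .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi_y$ be the cut-off for the pair $(x,y)$. Order the finite set $Y$, and put $\phi_y=\psi_y\prod_{y'<y}(1-\psi_{y'})$. Then $\sum_y\phi_y=1-\prod_y(1-\psi_y)$. If $\rho(x,w)\ge t$, the point $y$ at time $t$ on a rough geodesic from $x$ to $w$ lies in $Y$, and $w\in U_\kappa(x,y)$. This proves (a). Part (b) holds for the $\psi_y$, hence for the $\phi_y$, once $A_0$ is large.

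On each edge, $|d\phi_y|\le\sum_{y'}|d\psi_{y'}|$, where the sum is over those $y'$ for which $U_{y'}$ meets $U_y$. By Lemma \ref{lem:cones}(c) these $y'$ are at bounded distance from $y$. Hence $\|d\phi_y\|_{q,\eps_0,y}\prec1$. Finally,
\[
D_y\omega(\tau)=\sum_{\sigma}\pm\big(\phi_y(\dot\sigma)-\phi_y(\dot\tau)\big)\,\omega(\sigma),
\]
summed over the codimension one faces $\sigma$ of $\tau$. So (c) follows from (b), H\"older's inequality and bounded geometry.
\end{proof}

Since $d^2=0$, we have $D_yd=-dD_y$.

\section{Basic calculation}

The next Proposition moves a cocycle deep into the cone which supports it, and makes it small in $\ell^r$. Its hypotheses concern only the larger exponent $p$.

\begin{proposition}\label{prop:basic}
Suppose (Cplx), and that $X$ has $q$-cut-offs. Let $j\ge2$ and $1/r=1/p+1/q\le1$. Assume $(\Rad_{j-1,p})$, and if $p<\infty$ assume also $(\Ex_{j-1,p})$.

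Given $A,\eps>0$, there are $A',\eps'>0$ such that for all $\alpha,t_0>0$ there is $K$ with the following property. Let $o,x\in X^0$, and let $z\in C^j$ be a cocycle supported in $U_A(o,x)$ with $\|z\|_{r,\eps,x}\le1$. Then
\[
z=d\beta+z',\qquad\|\beta\|_{r,\eps',x}\le K,\qquad\|z'\|_{r,\eps',x}\le\alpha,
\]
where $\beta$ and $z'$ are supported in $U_{A'}(o,x)$, and $z'$ vanishes within distance $t_0$ of $x$.
\end{proposition}

It is important that $A'$ and $\eps'$ do not depend on $\alpha$ or $t_0$.

\begin{proof}
Let $h^v$, $v\in X^0$, be the operators from $(\Rad_{j-1,p})$, with aperture $A_1$ and decay exponent $\eps_1$. Fix $0<\eps'<\min(\eps,\eps_0,\eps_1)$. Put $B=A+A_1$ and $A'=B+\delta$.

Apply Lemma \ref{lem:partition} at $x$, with a large $t$ to be chosen below. Until then, implied constants are independent of $t$. For $y\in Y$ put
\[
\theta=h^oz,\qquad\theta_y=h^yz,\qquad\omega_y=\theta-\theta_y .
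\]
Both $\theta$ and $\theta_y$ are primitives of $z$, so $\omega_y$ is a cocycle of degree $j-1\ge1$. The cochain $\theta$ is supported in $U_B(o,x)$. As $r<p$, we have $\|z\|_{p,\eps',x}\le1$. Lemma \ref{lem:operators} then gives $\|\theta\|_p\prec1$ and
\begin{equation}\label{eq:omega}
\|\omega_y\|_{p,\eps',x}\prec1\quad\text{if }p<\infty,\qquad\|\omega_y\|_\infty\prec1\quad\text{if }p=\infty.
\end{equation}

\emph{The decomposition.} Let $Y_0$ consist of the $y\in Y$ for which $U_y$ meets $U_B(o,x)$. All sums below are over $Y_0$. Put $\chi=\sum\phi_y$. Then $(1-\chi)\theta$ is supported within distance $t$ of $x$, and
\[
\theta=(1-\chi)\theta+\sum\phi_y(\theta_y+\omega_y).
\]
Applying $d$, we get
\[
z=d\big((1-\chi)\theta\big)+\sum\big(\phi_yz+D_y\theta_y+D_y\omega_y\big).
\]
For any cochains $\eta_y\in C^{j-2}$ we have $D_y\omega_y=D_y(\omega_y-d\eta_y)-dD_y\eta_y$. Hence $z=d\beta+z'$ with
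\begin{equation}\label{eq:decomp}
\begin{aligned}
\beta&=(1-\chi)\theta-\sum D_y\eta_y,\\
z'&=\sum\big(\phi_yz+D_y\theta_y\big)+\sum D_y(\omega_y-d\eta_y).
\end{aligned}
\end{equation}

\emph{The first sum in $z'$.} Put $U'_y=U_{A_0+A_1}(x,y)$. Since $h^y$ is radial from $y$, Lemma \ref{lem:cones}(b) shows that the values of $\theta_y$ on $U_y$ depend only on the values of $z$ on $U_y'$. By Lemmas \ref{lem:partition}(c) and \ref{lem:operators},
\[
\|D_y\theta_y\|_{r,\eps',y}\prec\|h^y(\one_{U_y'}z)\|_p\prec\|\one_{U'_y}z\|_{p,\eps',y}\le\|\one_{U'_y}z\|_{r,\eps',y}.
\]
On $U'_y$, the function $\rho(x,\cdot)$ differs from $t+\rho(y,\cdot)$ by a bounded amount. So we may move the centre of the weight from $y$ to $x$ on both sides, and
\[
\|\phi_yz+D_y\theta_y\|_{r,\eps',x}\prec\|\one_{U'_y}z\|_{r,\eps',x}.
\]
The cones $U'_y$ have bounded overlap, and on them $\rho(x,\cdot)\ge t-\kappa-2A_0-2A_1$. Taking $r$-th powers and summing, we obtain
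\begin{equation}\label{eq:first-sum}
\Big\|\sum\big(\phi_yz+D_y\theta_y\big)\Big\|_{r,\eps',x}\prec\big\|\one_{\bigcup U'_y}z\big\|_{r,\eps',x}\prec e^{-(\eps-\eps')t}.
\end{equation}

Now fix $t$, independently of $o$, $x$ and $z$, so large that the left side of \eqref{eq:first-sum} is at most $\alpha/2$ and
\[
t-\kappa>A_0+B+2\delta,\qquad t-\kappa-2A_0>t_0 .
\]
By Lemma \ref{lem:cones}(e), each $U_y$ with $y\in Y_0$ lies in $U_{A'}(o,x)$. It also misses the ball of radius $t_0$ about $x$. So the assertions about supports hold for any choice of the $\eta_y$.

\emph{The choice of $\eta_y$.} From here on constants may depend on $t$. In particular, $|Y_0|$ and $\rho(x,y)$ are bounded, and $\|(1-\chi)\theta\|_{r,\eps',x}\prec1$.

Suppose $p<\infty$, and let $\alpha'>0$. By \eqref{eq:omega} and $(\Ex_{j-1,p})$, we can choose $\eta_y$ with $\|\omega_y-d\eta_y\|_p\le\alpha'$ and $\|\eta_y\|_p\le K'$, where $K'$ does not depend on $o$, $x$, $z$ or $y$. Lemma \ref{lem:partition}(c) gives
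\[
\Big\|\sum D_y(\omega_y-d\eta_y)\Big\|_{r,\eps',x}\prec\alpha',\qquad\Big\|\sum D_y\eta_y\Big\|_{r,\eps',x}\prec K'.
\]
Choosing $\alpha'$ small finishes this case.

Suppose $p=\infty$. Apply to $\omega_y$ the operator of Lemma \ref{lem:naive} based at $y$. Since $j-1\ge1$, this gives $\eta_y$ with $d\eta_y=\omega_y$, so the last sum in \eqref{eq:decomp} vanishes. By Lemma \ref{lem:operators}(b), $|\eta_y|\prec1+\rho(y,\cdot)$. As $\eps'<\eps_0$, Lemma \ref{lem:partition}(c) gives $\|D_y\eta_y\|_{r,\eps',y}\prec1$. This bounds $\beta$.
\end{proof}

\section{Improving the exponent}

We now iterate the basic calculation to build a new radial contraction.

\begin{proposition}\label{prop:improve}
Suppose (Cplx), and that $X$ has $q$-cut-offs. Let $k\ge1$ and $1/r=1/p+1/q\le1$. Assume $(\Rad_{k,p})$, and if $p<\infty$ assume also $(\Ex_{k,p})$. Then $(\Rad_{k,r})$ holds.
\end{proposition}

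\begin{proof}
The hypotheses of Proposition \ref{prop:basic} hold for every $j>k$. Indeed, $(\Rad_{j-1,p})$ follows from $(\Rad_{k,p})$. When $p<\infty$, property $(\Ex_{j-1,p})$ is assumed for $j-1=k$, and follows from \eqref{eq:vanish} and Lemma \ref{lem:ex} for $j-1>k$.

Property $(\Rad_{j,r})$ is vacuous for $j\ge\dim X$. It therefore suffices to deduce $(\Rad_{j-1,r})$ from $(\Rad_{j,r})$, for $j>k$. Fix $o$, and let $g$ denote the operators given by $(\Rad_{j,r})$. All constants will be independent of $o$.

For a $j$-simplex $\sigma$, put $z_\sigma=\one_\sigma-gd\one_\sigma$. This is a cocycle, because $dgd=d$ on $C^j$. For suitable $A,L,\eps>0$, it is supported in $U_A(o,\sigma)$ and $\|z_\sigma\|_{r,\eps,\sigma}\le L$. Apply Proposition \ref{prop:basic} to $z_\sigma/L$, with $x=\dot\sigma$, with $t_0=2A'+\delta+1$, and with $\alpha$ to be chosen. We get $z_\sigma=d\beta_\sigma+z'_\sigma$. Let $P$ and $R$ be the matrices with columns $\beta_\sigma$ and $z'_\sigma$. They are $A'$-radial from $o$, and on $C^j$ we have
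\begin{equation}\label{eq:parametrix}
1-R=dP+gd,\qquad dR=0 .
\end{equation}

The columns of $R$ satisfy $\|R\one_\sigma\|_{r,\eps',\sigma}\le L\alpha$, and $A',\eps'$ do not depend on $\alpha$. By Lemma \ref{lem:operators}(a), we can choose $\alpha$ so that $R$ has operator norm at most $1/2$ for each of the norms $\|\cdot\|_{r,\eps'/2,x}$, $x\in X^0$. With this choice, $P$ is bounded for these norms, uniformly in $x$.

If $R(\tau,\sigma)\ne0$, then
\[
\rho(o,\tau)\ge\rho(o,\sigma)+t_0-2A'=\rho(o,\sigma)+\delta+1 .
\]
So each row of $S=\sum_{n\ge0}R^n$ is a finite sum, and by Lemma \ref{lem:cones}(d) the matrix $S$ is $(A'+\delta)$-radial from $o$. It has norm at most $2$ for the above norms. Moreover $(1-R)S=1$ and $dS=d$. Multiplying the first identity in \eqref{eq:parametrix} on the right by $S$ gives
\[
1=d(PS)+gd\qquad\text{on }C^j .
\]
The operator $PS$ is $(2A'+\delta)$-radial from $o$, and $\|PS\one_\sigma\|_{r,\eps'/2,\sigma}\prec1$. Setting $g=PS$ on $C^j$ proves $(\Rad_{j-1,r})$.
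\end{proof}

\section{Geometric control}

It remains to construct cut-offs. For groups we use the extension of Lipschitz functions from the boundary, as in \cite{BP}.

\begin{proposition}\label{prop:cutoff-group}
Suppose (Hyp). The Rips complex $X$ has $q$-cut-offs for all $q\ge1$ with $q>Q$.
\end{proposition}

\begin{proof}
By translation we may take $x=1$. All Gromov products are based at $1$, and $|y|=\rho(1,y)$. Enlarge $\delta$ so that the hyperbolicity inequality holds on $\Gamma\cup\partial\Gamma$. There is $M$ such that each $y\in\Gamma$ has a point $\xi_y\in\partial\Gamma$ with $\langle y,\xi_y\rangle\ge|y|-M$.

Let $\mathsf d$ be a visual metric, comparable to $e^{-a\langle\cdot,\cdot\rangle}$. Choose an Ahlfors $Q'$-regular metric $\mathsf d'$ quasisymmetric to $\mathsf d$, with $Q'<q$. Put
\[
\lambda(y)=\max\{\mathsf d'(\xi_y,\xi_{y'})\mid y'\text{ is adjacent to }y\text{ in }X\}.
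\]
For such $y'$ we have $\mathsf d(\xi_y,\xi_{y'})\prec e^{-a|y|}$. By quasisymmetry, the $\mathsf d$-ball of radius $e^{-a|y|}$ about $\xi_y$ contains a $\mathsf d'$-ball of radius comparable to $\lambda(y)$. For $|y|=m$, these $\mathsf d$-balls have bounded overlap. Ahlfors regularity therefore gives $\sum_{|y|=m}\lambda(y)^{Q'}\prec1$.

A quasisymmetric map between bounded uniformly perfect spaces is H\"older \cite[Corollary 11.5]{Hei}. So $\lambda(y)\prec e^{-a'|y|}$ for some $a'>0$, and
\begin{equation}\label{eq:lambda}
\sum_{|y|=m}\lambda(y)^q\prec e^{-a'(q-Q')m}.
\end{equation}

By compactness, there are $c>0$ and $B>\kappa+2\delta$ such that $\mathsf d'(\xi,\zeta)\ge2c$ when $\langle\xi,\zeta\rangle\le\kappa+2\delta$, and $\mathsf d'(\xi,\zeta)\le c$ when $\langle\xi,\zeta\rangle\ge B$. Put $A=B+M+2\delta$. Let $F:\R\to[0,1]$ be Lipschitz, equal to $0$ on $[0,c]$ and to $1$ on $[2c,\infty)$. Given $o$, define
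\[
\psi(y)=\begin{cases}1&\text{if }\min(|o|,|y|)\le A,\\ F(\mathsf d'(\xi_o,\xi_y))&\text{otherwise.}\end{cases}
\]
Suppose $|o|,|y|>A$. Two applications of hyperbolicity show that $\langle o,y\rangle\le\kappa$ implies $\langle\xi_o,\xi_y\rangle\le\kappa+2\delta$, and that $\langle o,y\rangle>A$ implies $\langle\xi_o,\xi_y\rangle\ge B$. Since $\langle o,y\rangle\le\min(|o|,|y|)$, it follows that $\psi=1$ on $U_\kappa(o,1)$ and $\psi=0$ outside $U_A(o,1)$.

Outside a fixed finite set of edges, $|d\psi|\prec\lambda(y)$ on the edges at $y$. By \eqref{eq:lambda}, $\|d\psi\|_{q,\eps_0,1}\prec1$ for small $\eps_0$.
\end{proof}

Now let $M$ be the manifold of Theorem \ref{thm:manifold}. Let $X^0\subset M$ be a maximal $1$-separated set, with the Riemannian distance $\rho$. Let $X$ be the nerve of the cover of $M$ by the open balls of radius $2$ about $X^0$. These balls are convex and $M$ has bounded geometry. So $X$ satisfies (Cplx), and the $L^p$ de Rham theorem gives $H^k_p(X)\cong L^pH^k(M)$ for $1<p<\infty$ \cite{P1}.

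\begin{proposition}\label{prop:cutoff-manifold}
This complex has $q$-cut-offs for all $q>(n-1)b$, and $H^n_1(X)\ne0$.
\end{proposition}

\begin{proof}
A CAT($-1$) space is strongly hyperbolic \cite{NS}, which means that $e^{-\langle\cdot,\cdot\rangle_x}$ satisfies the triangle inequality. Let $F:\R\to[0,1]$ be Lipschitz, equal to $0$ on $[0,e^{-\kappa-1}]$ and to $1$ on $[e^{-\kappa},\infty)$. Put $\psi(y)=F(e^{-\langle o,y\rangle_x})$. Then $\psi=1$ on $U_\kappa(o,x)$, $\psi=0$ outside $U_{\kappa+1}(o,x)$, and $|d\psi|\prec e^{-\rho(x,\cdot)}$. By volume comparison, a ball of radius $R$ contains $O(e^{(n-1)bR})$ vertices. This proves the first claim.

Take a smooth partition of unity subordinate to the cover, with bounded gradients. Its Whitney forms define a cochain map $W$, bounded from $\ell^1$ to $L^1$, which induces the isomorphism $H^n_c(X;\R)\cong H^n_c(M;\R)=\R$. The functional $\omega\mapsto\int_MW\omega$ is thus continuous on $\ell^1$ and non-zero on some finitely supported cocycle. By Stokes' theorem and density, it vanishes on the coboundaries of $\ell^1$ cochains. Hence $H^n_1(X)\ne0$.
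\end{proof}

\section{Proofs of the main results}

Both theorems of the Introduction follow from one statement about complexes.

\begin{theorem}\label{thm:complex}
Suppose (Cplx). Let $Q\ge1$ be such that $X$ has $q$-cut-offs for all $q>Q$, and suppose that $H^m_1(X)\ne0$ for some $m\ge2$. Then there are numbers $0=a_0<a_1<\dots<a_{m-1}\le1$ with $a_k-a_{k-1}\ge1/Q$, such that for each $1\le k\le m-1$:
\begin{enumerate}
\item $H^k_p(X)\ne0$ whenever $a_k-1/Q<1/p<a_k$, and $\Hb^k_p(X)\neq0$ for these $p$ if $X$ is cocompact;
\item $H^j_p(X)=0$ whenever $j>k$ and $0<1/p<a_k$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $1\le k\le m-1$, define
\[
a_k=\sup\{1/p\mid1\le p\le\infty\text{ and }(\Rad_{k,p})\text{ holds}\}.
\]
The set is non-empty by Lemma \ref{lem:naive}. Property $(\Rad_{k,p})$ holds whenever $1/p<a_k$, so (2) follows from \eqref{eq:vanish}. Since $H^m_1(X)\ne0$, \eqref{eq:vanish} also shows that $(\Rad_{k,1})$ fails.

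Suppose that $(\Rad_{k,p})$ holds, and that either $p=\infty$ or $(\Ex_{k,p})$ holds. Then $p>1$. Proposition \ref{prop:improve} gives $(\Rad_{k,r})$ for every $r\ge1$ with $1/p<1/r<1/p+1/Q$. As $r=1$ is impossible, we must have $1/p+1/Q\le1$, and then
\begin{equation}\label{eq:gain}
1/p+1/Q\le a_k .
\end{equation}

We use \eqref{eq:gain} three times. Taking $k=1$ and $p=\infty$ gives $a_1\ge1/Q$.

Next, let $k\ge2$ and $0<1/p<a_{k-1}$. Then $(\Rad_{k,p})$ holds and $H^k_p(X)=0$, so $(\Ex_{k,p})$ holds by Lemma \ref{lem:ex}. Letting $1/p\to a_{k-1}$ in \eqref{eq:gain} gives $a_k\ge a_{k-1}+1/Q$.

Finally, let $a_k-1/Q<1/p<a_k$. Then $p<\infty$ and $(\Rad_{k,p})$ holds, while \eqref{eq:gain} is false. Hence $(\Ex_{k,p})$ fails, and Lemma \ref{lem:ex} gives (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:p=1} below, $N\ge1$ and $\Hb^N(\Gamma,\ell^1\Gamma)\ne0$. There is no $\ell^p$-cohomology in degree $0$, as $\Gamma$ is infinite. There is none above degree $N$, by the definition of $N$. This settles the case $N=1$.

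If $N\ge2$, then $\Gamma$ is not virtually free. Its boundary then has positive topological dimension, so $Q\ge1$. Apply Theorem \ref{thm:complex} to the Rips complex with $m=N$, using Proposition \ref{prop:cutoff-group}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:manifold}]
By Proposition \ref{prop:cutoff-manifold}, Theorem \ref{thm:complex} applies with $m=n$ and $Q=(n-1)b$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:betti}]
The spacing of the numbers $a_j$ gives
\[
a_k\ge\frac kQ>\frac12,\qquad a_k-\frac1Q\le1-\frac{N-k}{Q}=1-\frac kQ<\frac12 .
\]
By Theorem \ref{thm:main}, $\Hb^k(\Gamma,\ell^2\Gamma)\neq0$ and $H^j(\Gamma,\ell^2\Gamma)=0$ for $j>k$. Thus $b^{(2)}_k(\Gamma)>0$, and the higher $\ell^2$-Betti numbers vanish. For a manifold, the lower ones vanish by Poincar\'e duality. The formula $\chi(M)=\sum_j(-1)^jb_j^{(2)}(\Gamma)$ \cite[Theorem 1.35]{Luck} then gives the sign.
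\end{proof}

\section{The case of $p=1$}

The following argument is standard homological algebra. It shows that $\ell^1\Gamma$ detects the top degree among all uniformly bounded representations.

\begin{proposition}\label{prop:p=1}
Suppose (Hyp). Then $N\ge1$ and $\Hb^N(\Gamma,\ell^1\Gamma)\ne0$.
\end{proposition}

\begin{proof}
Let $\mathcal A=\ell^1\Gamma$, and let $P_*$ be the real chain complex of the Rips complex. The complex $E^*=\operatorname{Hom}_\Gamma(P_*,\mathcal A)$ is a finite complex of finitely generated projective right $\mathcal A$-modules, and it computes $H^*(\Gamma,\ell^1\Gamma)$. A uniformly bounded representation $\mathcal V$ is a left $\mathcal A$-module, and
\[
\operatorname{Hom}_\Gamma(P_*,\mathcal V)=E^*\otimes_{\mathcal A}\mathcal V .
\]

If $E^*$ were exact, it would be contractible, contradicting $H^0(\Gamma,\R)\ne0$. Let $m$ be the largest degree with $H^m(E^*)\ne0$. Then $m\ge1$, since $\Gamma$ is infinite. Using projectivity and descending from the top degree, we split $E^*$ as the direct sum of a contractible complex and
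\[
E^0\to\dots\to E^{m-1}\to Z^m ,
\]
where $Z^m$ is the module of $m$-cocycles. Hence $H^j(\Gamma,\mathcal V)=0$ for all $j>m$ and all $\mathcal V$, so $m=N$.

The closed submodule $Z^N$ is a direct summand of $E^N$, so there is a surjective module map $\mathcal A^l\to Z^N$. Suppose that $dE^{N-1}$ is dense in $Z^N$. We can then move the images of the $l$ generators into $dE^{N-1}$ by an arbitrarily small perturbation. Surjectivity of operators between Banach spaces is an open condition, so the perturbed map is still onto. Thus $dE^{N-1}=Z^N$, contradicting the choice of $m$.
\end{proof}

For $k<N$, the exponents in Theorem \ref{thm:main} lie in $(1,\infty)$, so the coefficient spaces are uniformly convex. Our argument does not in general produce Hilbert space coefficients. It therefore suggests, but does not answer, a higher degree form of Shalom's problem.

\begin{question}
Suppose (Hyp), and let $2\le k<N$. Is there a uniformly bounded representation $\mathcal H$ of $\Gamma$ on a Hilbert space with $H^k(\Gamma,\mathcal H)\ne0$?
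\end{question}

\end{document}
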